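\documentclass[12pt]{article}
\usepackage{mathtools,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\cto}{\rightsquigarrow}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{$H$-convergence without coercivity}
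\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The compactness theorem of Murat and Tartar is shown to hold without any sign condition. A bounded sequence of real conductivity matrices is relatively compact for $H$-convergence if and only if the associated Dirichlet problems are uniformly well-posed. The result extends to nonlinear, non-monotone systems. For $N$ real equations in $d$ dimensions the limit is always a pointwise constitutive relation, and it is guaranteed to be single-valued precisely when $N<d$. As applications, we determine the $G$-closure of two isotropic phases of opposite sign, for every non-critical contrast in the plane and for contrasts outside an explicit interval in higher dimensions, and we prove stochastic homogenisation under uniform well-posedness alone.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s:int}

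At optical frequencies the permittivity of a metal is, up to small losses, negative. A mixture of a metal and a dielectric thus leads, in the quasistatic regime, to the equation
\begin{equation}\label{eq:dir}
  -\dive a\nabla u=f\in H^{-1}(\Omega),\qquad u\in H_0^1(\Omega),
\end{equation}
with a coefficient that changes sign. Here and throughout, $\Omega\subseteq\R^d$ is non-empty, open and bounded, and $d\geq2$. The Lax--Milgram lemma does not apply to such a coefficient. Nevertheless, $a\in L_\infty(\Omega)^{d\times d}$ is often \textbf{well-posed}, by which we mean that \eqref{eq:dir} has exactly one solution for every $f$; see, e.g., \cite{BCC12}.

Fine mixtures are modelled by sequences of coefficients. A sequence $(a_n)_n$ of well-posed coefficients \textbf{$H$-converges} to a well-posed $a$ if, for every $f$, the corresponding solutions satisfy
\[
  u_n\wto u\text{ in }H_0^1(\Omega),\qquad a_n\nabla u_n\wto a\nabla u\text{ in }L_2(\Omega)^d.
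\]
By the theorem of Murat and Tartar \cite{MT97}, due to Spagnolo \cite{S68} in the symmetric case, every bounded and uniformly coercive sequence has an $H$-convergent subsequence. Extracting a limit of the solution operators is easy. The substance of the theorem is that this limit is \emph{local}, that is, again given by a matrix field, whatever the geometry of the mixture.

We ask whether the same is true without coercivity. For sign-changing coefficients, local limits have been obtained for periodic media \cite{BR16,BDT19,BCRR21}. For general sequences, the available compactness results \cite{W18} produce an operator on $L_2(\Omega)^d$ that is not known to be local. The doubt is justified: in a weaker sense of convergence, sign-changing laminates can have degenerate or nonlocal limits \cite{W22b}. To our knowledge the question has remained open. Its answer is the following.

\begin{thmABC}[compactness without coercivity]\label{thm:A}
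Let $(a_n)_n$ be a bounded sequence of well-posed coefficients in $L_\infty(\Omega)^{d\times d}$. Assume that the $a_n$ are real, or that they are complex and $d\geq3$. Then the following conditions are equivalent:
\begin{enumerate}
\item[(i)] $\sup_n\|(\dive a_n\nabla)^{-1}\|_{H^{-1}\to H_0^1}<\infty$;
\item[(ii)] every subsequence has a further subsequence that $H$-converges to a well-posed $a\in L_\infty(\Omega)^{d\times d}$.
\end{enumerate}
In the real case there is then $c>0$ such that every limit satisfies $|\xi\cdot a(x)\xi|\geq c|\xi|^2$ for a.e.\ $x$ and all $\xi\in\R^d$. Thus $a(x)$ is either positive or negative definite.
\end{thmABC}

Linearity plays no role in the proof. To state the general result, let $\K\in\{\R,\C\}$, $N\geq1$ and $M\coloneqq\K^{N\times d}$. Let $\pi$ be the orthogonal projection of $L_2(\Omega;M)$ onto $\cG\coloneqq\{\nabla u;u\in H_0^1(\Omega)^N\}$. For a pair $z=(E,J)$ consisting of a field and a flux put
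\[
  Q(E,J)\coloneqq((1-\pi)E,\pi J).
\]
This is an orthogonal projection in $L_2(\Omega;M\times M)$. Its kernel $\cG\times\cG^\perp$ consists of the pairs in which $E$ is a gradient and $\dive J=0$. Hence $Qz$ collects the sources of $z$.

A \textbf{law} $\Lambda$ assigns to each $x\in\Omega$ a non-empty closed set $\Lambda(x)\subseteq M\times M$, such that $\dist(\zeta,\Lambda(\cdot))$ is measurable for each $\zeta$. We write $L_2(\Lambda)$ for the set of square integrable $z$ with $z(x)\in\Lambda(x)$ a.e. A coefficient is identified with the law formed by its graphs. For $K\geq1$ let $\cW(K)$ be the set of laws, modulo null sets, satisfying
\begin{enumerate}
\item[\textbf{(w1)}] $Q$ maps $L_2(\Lambda)$ onto $\ran(Q)$;
\item[\textbf{(w2)}] $\|z-z'\|\leq K\|Q(z-z')\|$ for all $z,z'\in L_2(\Lambda)$;
\item[\textbf{(w3)}] the \textbf{solution operator} $S_\Lambda\coloneqq(Q|_{L_2(\Lambda)})^{-1}$ satisfies $\|S_\Lambda0\|\leq K$.
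\end{enumerate}
For instance, let $a(x,\cdot)$ be uniformly Lipschitz with $a(x,0)=0$. Then $a$ belongs to some $\cW(K)$ exactly if $-\dive a(x,\nabla u+F)=f$ has a unique solution $u\in H_0^1(\Omega)^N$, depending Lipschitz continuously on $(F,f)\in L_2\times H^{-1}$. We say that $(\Lambda_n)_n$ \textbf{$H$-converges} to $\Lambda$ if $S_{\Lambda_n}F\wto S_\Lambda F$ for all $F\in\ran(Q)$. This agrees with the previous definition in the setting of Theorem \ref{thm:A}, see Remark \ref{rem:same}.

\begin{thmABC}[compactness for nonlinear systems]\label{thm:B}
(a) $H$-convergence turns $\cW(K)$ into a compact metrisable space. The linear laws form a closed subset.

(b) If $\dim_\R\K^N<d$, then every $\Lambda\in\cW(K)$ is the graph of a Carath\'eodory function $a\colon\Omega\times M\to M$ that is $K$-Lipschitz in the second variable.

(c) If $\dim_\R\K^N\geq d$, then some $\cW(K)$ contains an $L_\infty$-bounded sequence of self-adjoint linear coefficients whose $H$-limit is not a graph.
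\end{thmABC}

In particular, complex coefficients in the plane are a genuine exception to Theorem \ref{thm:A}.

We give two applications. The first is the $G$-closure problem, which asks for all effective matrices obtainable from given phases. For two positive isotropic phases it was solved in \cite{MT85,LC86}. For phases $1$ and $-\kappa$, symmetry and definiteness turn out to be the only restrictions.

\begin{thmABC}[$G$-closure of two phases of opposite sign]\label{thm:C}
Let $\kappa>0$ with $\kappa\notin[\frac1{d-1},d-1]$; for $d=2$ this means $\kappa\neq1$. Every real symmetric $a\in L_\infty(\Omega)^{d\times d}$ that is uniformly positive definite or uniformly negative definite is the $H$-limit of well-posed scalar coefficients with values in $\{1,-\kappa\}$. Conversely, every $H$-limit of such coefficients is symmetric and definite at a.e.\ point.
\end{thmABC}

The second application concerns random media. Let $(\tau_k)_{k\in\Z^d}$ be an ergodic, measure preserving action on a probability space. A \textbf{stationary law} is a family of laws $\Lambda(\omega,\cdot)$ on $\R^d$ with $\Lambda(\omega,x+k)=\Lambda(\tau_k\omega,x)$, such that $\dist(\zeta,\Lambda(\omega,x))$ is jointly measurable and bounded in $(\omega,x)$ for each $\zeta$.

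\begin{thmABC}[stochastic homogenisation]\label{thm:D}
For every stationary law there is a deterministic closed set $\Lambda_{\hom}\subseteq M\times M$ such that the following holds for almost every $\omega$. Let $\varepsilon_n\downarrow0$, and let $(\Lambda_n)_n$ be a sequence in some $\cW(K)$ that, on each compact subset of $\Omega$, eventually coincides with $\Lambda(\omega,\cdot/\varepsilon_n)$. Then $(\Lambda_n)_n$ $H$-converges to the constant law $\Lambda_{\hom}$.
\end{thmABC}

Let us place these results in the literature. Compactness is known for linear operators that are coercive in an integral sense \cite{ZKON79} and for monotone, possibly multivalued, laws \cite{CDD90,FMT09}. Waurick's nonlocal $H$-convergence \cite{W18}, formulated as the Schur topology in \cite{W22a}, makes sense for non-coercive operators, and our convergence of laws is its nonlinear version. That Schur limits of multiplication operators are multiplication operators is known under uniform coercivity; the most general result of this kind is in \cite{BPW26}.

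For sign-changing coefficients, the closest predecessor of Theorem \ref{thm:A} is due to Bonnetier, Dapogny and Triki \cite{BDT19}, who extend the theorem of Murat and Tartar to periodic arrays of inclusions. The articles \cite{BR16,BCRR21} and \cite[Section 6.2]{DGJ26} also treat periodic media. Milton \cite{M10} showed by lamination formulas that media with eigenvalues of both signs generate arbitrary real symmetric tensors. Those formulas do not assert convergence of the solutions of \eqref{eq:dir}. Theorem \ref{thm:C} identifies the tensors for which such convergence can be achieved.

Separating a pointwise relation from linear differential constraints is the viewpoint of Tartar's compensated compactness and of data-driven elasticity \cite{CMO18}. Our proof of Theorem \ref{thm:B} needs neither the div-curl lemma nor an adjoint problem. We cut two sequences of solutions along a suitable set and glue the pieces. This preserves any pointwise law, and the oscillations contribute nothing to the sources in the limit. Locality then follows from the description of decomposable sets by Hiai and Umegaki \cite{HU77}. Related localisation arguments are familiar from $\Gamma$-convergence under differential constraints \cite{BFL00}, and measurable multifunctions were used for monotone laws in \cite{CDD90}.

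Section \ref{s:pre} contains preliminaries. Parts (a), (b) and (c) of Theorem \ref{thm:B} are proved in Sections \ref{s:comp}, \ref{s:point} and \ref{s:sharp}, and Theorem \ref{thm:A} at the end of Section \ref{s:point}. The applications occupy Sections \ref{s:G} and \ref{s:rand}, and Section \ref{s:con} concludes.

Scalar products are linear in the second argument. Unlabelled norms $\|\cdot\|$ are $L_2$-norms, and $H_0^1$ is normed by $\|\nabla u\|$. We write $v\otimes\xi=v\xi^\top$. Functions on subsets of $\Omega$ are extended by zero.

\section{Laws and their solution operators}\label{s:pre}

We begin with the relation between $S_\Lambda$ and the Schur topology. Let $a$ be a bounded linear coefficient, written as a block operator $(a_{jk})_{j,k\in\{0,1\}}$ on $\cG\oplus\cG^\perp$. Both $\nabla\colon H_0^1\to\cG$ and $\dive\colon\cG\to H^{-1}$ are isometric isomorphisms. Hence $a$ is well-posed if and only if $a_{00}$ is invertible, and then $\|(\dive a\nabla)^{-1}\|=\|a_{00}^{-1}\|$; see \cite[Theorem 3.1]{TW14}.

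\begin{lemma}\label{lem:schur}
If $\|a\|\leq\beta$ and $\|a_{00}^{-1}\|\leq C$, then $a\in\cW(K)$ for $K=(1+\beta)(1+C+C\beta)$. For $(F_1,F_0)\in\cG^\perp\times\cG$, the pair $(E,J)=S_a(F_1,F_0)$ is given by
\begin{equation}\label{eq:schur}
\begin{aligned}
 E&=F_1+a_{00}^{-1}F_0-a_{00}^{-1}a_{01}F_1,\\
 J&=F_0+a_{10}a_{00}^{-1}F_0+(a_{11}-a_{10}a_{00}^{-1}a_{01})F_1.
\end{aligned}
\end{equation}
Conversely, a bounded linear coefficient in $\cW(K)$ is well-posed.
\end{lemma}
\begin{proof}
The equation $Q(E,aE)=(F_1,F_0)$ says that $E=F_1+g$ with $g\in\cG$ and $a_{00}g=F_0-a_{01}F_1$. All assertions follow from this.
\end{proof}

The four operators in \eqref{eq:schur} are those whose weak convergence defines the Schur topology in \cite{W18,W22a}.

A set $\cM\subseteq L_2(\Omega;M\times M)$ is called \textbf{decomposable} if $\one_By+\one_{\Omega\setminus B}z\in\cM$ for all $y,z\in\cM$ and all measurable $B\subseteq\Omega$.

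\begin{theorem}[{\cite[Theorem 3.1 and Lemma 1.1]{HU77}}]\label{thm:HU}
A non-empty closed set $\cM\subseteq L_2(\Omega;M\times M)$ is decomposable if and only if $\cM=L_2(\Lambda)$ for a law $\Lambda$. In this case, if $(z_k)_k$ is dense in $\cM$, then $(z_k(x))_k$ is dense in $\Lambda(x)$ for a.e.\ $x$. In particular, $\cM$ determines $\Lambda$.
\end{theorem}

We also use that minimisers over $\Lambda(x)$ of a Carath\'eodory function, where they exist, can be chosen measurably in $x$; see \cite[Theorem 14.37]{RW98}.

\section{The compactness theorem}\label{s:comp}

Let $U\subseteq\Omega$ be open. We write \textbf{$z_n\cto z$ on $U$} if
\[
 z_n\wto z\text{ in }L_2(U;M\times M)\quad\text{and}\quad Q(\varphi(z_n-z))\to0\quad(\varphi\in C_c^\infty(U)).
\]
This property is unaffected by adding a strongly null sequence. It will always be verified by the following criterion.

\begin{lemma}\label{lem:cut}
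Suppose $z_n-z=(\nabla u_n,J_n)$ on $U$, where $u_n\wto0$ in $H^1(U)^N$, $J_n\wto0$ in $L_2(U;M)$ and $\dive J_n\to0$ in $H^{-1}(U)^N$. Then $z_n\cto z$ on $U$. This applies in particular if $z_n-z$ is a weakly null sequence in $\ker(Q)$.
\end{lemma}
\begin{proof}
By Rellich's theorem, $(1-\pi)(\varphi\nabla u_n)=-(1-\pi)(u_n\otimes\nabla\varphi)\to0$. Since $L_2(\Omega)$ embeds compactly into $H^{-1}(\Omega)$, we also have $\dive(\varphi J_n)=\varphi\dive J_n+J_n\nabla\varphi\to0$ in $H^{-1}(\Omega)^N$. The latter means $\pi(\varphi J_n)\to0$.
\end{proof}

Smooth cut-offs do not preserve a nonlinear law, whereas characteristic functions do. The next lemma allows us to pass from the former to the latter.

\begin{lemma}\label{lem:sharpcut}
Let $w_n\cto0$ on $U$, and assume that $|w_n|^2\,dx$ converges vaguely to a measure $\mu$ on $U$. If $A\Subset U$ is open and $\mu(\partial A)=0$, then
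\begin{equation}\label{eq:approx}
 \inf_{\varphi\in C_c^\infty(A)}\limsup_{n\to\infty}\|(\one_A-\varphi)w_n\|=0,
\end{equation}
and $Q(\one_Aw_n)\to0$. Every measurable $B\subseteq U$ can be approximated in Lebesgue measure by such sets $A$.
\end{lemma}
\begin{proof}
Let $A'\Subset A$ be open, and choose $0\leq\varphi\leq1$ with $\varphi=1$ on $A'$. Then $\limsup_n\|(\one_A-\varphi)w_n\|^2\leq\mu(\overline A\setminus A')$. This tends to $\mu(\partial A)=0$ as $A'$ exhausts $A$, proving \eqref{eq:approx}. Together with $Q(\varphi w_n)\to0$, it yields $Q(\one_Aw_n)\to0$.

For the last assertion, choose a compact $C\subseteq B$ and an open $O$ with $B\subseteq O\subseteq U$ and $|O\setminus C|$ small. Only countably many spheres with a given centre have positive $\mu$-measure. Thus $C$ is covered by finitely many balls $\Subset O$ with $\mu$-null boundary. Let $A$ be their union.
\end{proof}

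\begin{theorem}\label{thm:comp}
Let $(\Lambda_n)_n$ be a sequence in $\cW(K)$.

(a) A subsequence $H$-converges to some $\Lambda\in\cW(K)$.

(b) Assume that $(\Lambda_n)_n$ $H$-converges to $\Lambda$. Let $U\subseteq\Omega$ be open, $y_n(x)\in\Lambda_n(x)$ a.e.\ in $U$, and $y_n\cto y$ on $U$. Then $y(x)\in\Lambda(x)$ a.e.\ in $U$.
\end{theorem}
\begin{proof}
The maps $S_n\coloneqq S_{\Lambda_n}$ are $K$-Lipschitz on the separable space $\ran(Q)$, and $\|S_n0\|\leq K$. After passing to a diagonal subsequence, $S_nF\wto SF$ for all $F$. The map $S$ is $K$-Lipschitz, $\|S0\|\leq K$, and $QSF=F$. Consequently,
\[
 \cM\coloneqq\ran(S)=\{z;z=SQz\}
\]
is closed. Moreover, along any further subsequence,
\begin{equation}\label{eq:crit}
 \hat z_n\in L_2(\Lambda_n),\quad\hat z_n\wto\hat z,\quad Q\hat z_n\to Q\hat z\quad\Longrightarrow\quad\hat z\in\cM,
\end{equation}
because $\|\hat z_n-S_nQ\hat z\|\leq K\|Q\hat z_n-Q\hat z\|\to0$.

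Let $U$, $y_n$ and $y$ be as in (b), and let $z\in\cM$. We claim that
\begin{equation}\label{eq:glue}
 \one_By+\one_{\Omega\setminus B}z\in\cM\qquad(B\subseteq U\text{ measurable}).
\end{equation}
Put $z_n\coloneqq S_nQz$. Then $z_n-z$ is a weakly null sequence in $\ker(Q)$. By Lemma \ref{lem:cut},
\[
 w_n\coloneqq(y_n-y)-(z_n-z)\cto0\text{ on }U.
\]
Pass to a subsequence along which $|w_n|^2\,dx$ converges vaguely, and take $A$ as in Lemma \ref{lem:sharpcut}. Define
\[
 \hat z_n\coloneqq\one_Ay_n+\one_{\Omega\setminus A}z_n\in L_2(\Lambda_n),\qquad\hat z\coloneqq\one_Ay+\one_{\Omega\setminus A}z.
\]
Then $\hat z_n-\hat z=(z_n-z)+\one_Aw_n\wto0$ and $Q(\hat z_n-\hat z)=Q(\one_Aw_n)\to0$. By \eqref{eq:crit}, we obtain \eqref{eq:glue} for $B=A$. Since these sets approximate every $B$ and $\cM$ is closed, the claim follows.

For $y\in\cM$ we may take $U=\Omega$ and $y_n=S_nQy$. Hence $\cM$ is decomposable, and Theorem \ref{thm:HU} gives $\cM=L_2(\Lambda)$ for a law $\Lambda$. The properties of $S$ show that $\Lambda\in\cW(K)$ and $S=S_\Lambda$. This proves (a). In the situation of (b) we have $S=S_\Lambda$ from the outset, and the assertion is \eqref{eq:glue} with $B=U$.
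\end{proof}

No boundary condition is imposed on $y_n$ in (b). Thus the limit law also governs weak limits of solutions of other boundary value problems.

\begin{proof}[Proof of Theorem \ref{thm:B}(a)]
Choose dense sequences $(F_i)_i$ in $\ran(Q)$ and $(g_j)_j$ in $L_2(\Omega;M\times M)$. By (w2) and (w3), $H$-convergence in $\cW(K)$ is convergence of the countably many numbers $\langle g_j,S_\Lambda F_i\rangle$. These determine $\Lambda$ by Theorem \ref{thm:HU}. So $\cW(K)$ is metrisable, and it is compact by Theorem \ref{thm:comp}(a).

If the $\Lambda_n$ are linear, then so is the limit $S_\Lambda$, and $L_2(\Lambda)$ is a subspace. Apply Theorem \ref{thm:HU} to a countable dense subset that is closed under linear combinations with (complex) rational coefficients. It follows that $\Lambda(x)$ is a subspace for a.e.\ $x$.
\end{proof}

\section{Pointwise structure of well-posed laws}\label{s:point}

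We now deduce pointwise information from (w1) and (w2) by testing on thin slabs. For a unit vector $\xi\in\R^d$ define the orthogonal projection
\[
 Q_\xi(E,J)\coloneqq(E-E\xi\otimes\xi,\;J\xi\otimes\xi)
\]
in $M\times M$. Lebesgue points are understood in the $L_2$-sense.

\begin{lemma}\label{lem:slab}
Let $x_0$ be a Lebesgue point of $w\in L_2(\Omega;M\times M)$, and let $|\xi|=1$. Then there are sets $A_k\subseteq\Omega$ of positive measure with
\[
 |A_k|^{-1/2}\|\one_{A_k}w\|\to|w(x_0)|,\qquad\limsup_{k\to\infty}|A_k|^{-1/2}\|Q(\one_{A_k}w)\|\leq|Q_\xi w(x_0)|.
\]
\end{lemma}
\begin{proof}
Put $w_0\coloneqq w(x_0)$ and $w_1\coloneqq(1-Q_\xi)w_0$. Then $w_1=(v\otimes\xi,J)$ with $v\in\K^N$ and $J\xi=0$. Write points of $\R^d$ as $t\xi+y'$ with $y'\perp\xi$. Let $B'$ be the unit ball of $\xi^\perp$ and $D_\delta\coloneqq\{|t|<\delta,\ y'\in B'\}$. For $\eta\in C_c^\infty(\R^d)$ set $\psi\coloneqq\eta\max\{-\delta,\min\{t,\delta\}\}$ and
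\[
 g\coloneqq\big(v\otimes\nabla\psi,\;(\xi\cdot\nabla\psi)J-(J\nabla\psi)\otimes\xi\big).
\]
The first component is the gradient of a compactly supported function, and the second is divergence-free. Hence $g((\cdot-x_0)/r)\in\ker(Q)$ for small $r>0$. For $A=x_0+rD_\delta$ we obtain $|A|^{-1/2}\|\one_Aw\|\to|w_0|$ as $r\to0$, and
\[
 \limsup_{r\to0}|A|^{-1/2}\|Q(\one_Aw)\|\leq|D_\delta|^{-1/2}\|\one_{D_\delta}w_0-g\|_{L_2(\R^d)}.
\]
Since $J\xi=0$, we have $g=\one_{\{|t|<\delta\}}\eta w_1+O(\delta)$ in $L_2(\R^d)$. Also $|D_\delta|=2\delta|B'|$. As $\delta\to0$, the upper limit of the right-hand side is therefore at most
\[
 |Q_\xi w_0|+|w_1|\,|B'|^{-1/2}\|\one_{B'}-\eta\|_{L_2(\xi^\perp)}.
\]
The last term can be made arbitrarily small by the choice of $\eta$.
\end{proof}

\begin{proposition}\label{prop:ell}
Let $\Lambda\in\cW(K)$. For a.e.\ $x\in\Omega$,
\begin{equation}\label{eq:ell}
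 |\zeta-\zeta'|\leq K|Q_\xi(\zeta-\zeta')|\qquad(\zeta,\zeta'\in\Lambda(x),\ |\xi|=1).
\end{equation}
\end{proposition}
\begin{proof}
Let $(z_k)_k$ be dense in $L_2(\Lambda)$ and $w=z_k-z_l$. For every measurable $A$ we have $z_l+\one_Aw\in L_2(\Lambda)$, so $\|\one_Aw\|\leq K\|Q(\one_Aw)\|$. At a common Lebesgue point $x$ of all $z_k$, Lemma \ref{lem:slab} gives \eqref{eq:ell} for $\zeta=z_k(x)$ and $\zeta'=z_l(x)$. Theorem \ref{thm:HU} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(b)]
Since $\dim_\R\K^N<d$, every matrix in $M$ annihilates some real unit vector. Given $\zeta=(E,J)$ and $\zeta'=(E',J')$ in $\Lambda(x)$, choose $\xi$ with $(J-J')\xi=0$. Then \eqref{eq:ell} yields
\begin{equation}\label{eq:lip}
 |\zeta-\zeta'|\leq K|E-E'|.
\end{equation}
Thus the closed set $\Lambda(x)$ is the graph of a $K$-Lipschitz map $a(x,\cdot)$ on a closed set $D(x)\subseteq M$. It remains to prove $D(x)=M$ and measurability in $x$.

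Fix $e\in M$. Choose a measurable $z=(E,J)$ with $z(x)\in\Lambda(x)$ and $|E(x)-e|=\dist(e,D(x))$. Comparing with any element of $L_2(\Lambda)$ and using \eqref{eq:lip}, we see that $z\in L_2(\Lambda)$. Put $\nu\coloneqq e-E$. By minimality, every $(E',J')\in L_2(\Lambda)$ satisfies
\begin{equation}\label{eq:normal}
 2\Re\langle\nu(x),E'(x)-E(x)\rangle\leq|E'(x)-E(x)|^2\quad\text{a.e.}
\end{equation}
Suppose $\nu\neq0$. Take a Lebesgue point $x_0$ with $\nu(x_0)\neq0$, and a unit vector $\xi$ with $\nu(x_0)\xi=0$. Lemma \ref{lem:slab}, applied to $w=(0,\nu)$, provides a set $A$ such that $g\coloneqq\one_A\nu\neq0$ and $\|\pi g\|\leq\|g\|/(2K+2)$. For $t>0$ let
\[
 (E',J')\coloneqq S_\Lambda\big(Qz+tQ(g,0)\big).
\]
Then $\|E'-E\|\leq Kt\|g\|$ and $E'-E-tg\in\cG$. Therefore
\[
 \Re\langle g,E'-E\rangle=t\|g\|^2+\Re\langle\pi g,E'-E-tg\rangle\geq\tfrac t2\|g\|^2.
\]
Integrating \eqref{eq:normal} over $A$ gives $t\leq K^2t^2$, which is false for small $t$. Hence $\nu=0$. This shows that $e\in D(x)$ a.e.\ and that $a(\cdot,e)=J$ is measurable. Letting $e$ run through a countable dense set, we get $D(x)=M$ a.e.
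\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The uniform boundedness principle shows that (ii) implies (i). Assume (i). By Lemma \ref{lem:schur}, the sequence lies in some $\cW(K)$ with $N=1$, and by assumption $\dim_\R\K<d$. Theorem \ref{thm:B}(a),(b) shows that any subsequence has a further subsequence converging in $\cW(K)$ to a matrix field $a$ with $\|a\|\leq K$. This field is well-posed by Lemma \ref{lem:schur}. The choice $F_1=0$ in \eqref{eq:schur} gives the convergence of solutions and fluxes.

In the real case, take $\zeta=(\xi,a(x)\xi)$ and $\zeta'=0$ in \eqref{eq:ell}. This yields $1\leq K|\xi\cdot a(x)\xi|$ on the unit sphere. As the sphere is connected, the sign does not depend on $\xi$.
\end{proof}

\begin{remark}\label{rem:same}
In the setting of Theorem \ref{thm:A}, the two notions of $H$-convergence coincide. Indeed, convergence of solutions and fluxes implies (i), and it determines $a\nabla u$ for all $u\in H_0^1(\Omega)$. So the sequence has exactly one accumulation point in $\cW(K)$.

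It also follows that limits of self-adjoint coefficients are self-adjoint. Self-adjointness of $a$ means that $a_{00}^{-1}$ and $a_{11}-a_{10}a_{00}^{-1}a_{01}$ are self-adjoint and that $(a_{10}a_{00}^{-1})^*=a_{00}^{-1}a_{01}$. By \eqref{eq:schur}, these conditions pass to the limit.
\end{remark}

\section{Limits that are not coefficients}\label{s:sharp}

Throughout this section we assume $\dim_\R\K^N\geq d$. Then there is $J_0\in M$ with $|J_0|=1$ and $J_0\xi\neq0$ for all $\xi\in\R^d\setminus\{0\}$. Fix a ball $B\Subset\Omega$. For $s\in L_\infty(B;\R)$ let $\Lambda_s$ be the graph of the identity outside $B$, and put
\[
 \Lambda_s(x)\coloneqq\{(E,E+qJ_0);\ E\in M,\ q\in\K,\ \langle J_0,E\rangle=s(x)q\}\qquad(x\in B).
\]
Where $s\neq0$, this is the graph of the self-adjoint map $E\mapsto E+s^{-1}\langle J_0,E\rangle J_0$. Where $s=0$, it is not a graph. If $N=d$ and $J_0$ is a multiple of the identity, $\Lambda_0$ describes the Stokes system in $B$.

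\begin{lemma}\label{lem:stokes}
There are $\delta_0>0$ and $K$ such that $\Lambda_s\in\cW(K)$ whenever $\|s\|_\infty\leq\delta_0$.
\end{lemma}
\begin{proof}
We first show that $R\colon\cG\to L_2(B)$, $g\mapsto\langle J_0,g(\cdot)\rangle|_B$, is onto. Extend $h\in L_2(B)$ to a compactly supported $L_2$-function with integral zero. Define $u$ by its Fourier transform $\hat u(k)\coloneqq-i\hat h(k)J_0k/|J_0k|^2$. Since $\hat h$ is smooth and $\hat h(0)=0$, we have $u\in H^1(\R^d;\K^N)$, and $\langle J_0,\nabla u\rangle=h$. Multiplying $u$ by a function in $C_c^\infty(\Omega)$ that equals $1$ on $B$ proves surjectivity. Hence $RR^*\geq2\delta_0$ for some $\delta_0>0$, where $R^*q=\pi(qJ_0)$.

A pair $(E,E+qJ_0)$ with $q\in L_2(B)$ has sources $(F_1,F_0)$ if and only if $E=F_1+F_0-R^*q$. It then belongs to $L_2(\Lambda_s)$ if and only if
\[
 (RR^*+s)q=\langle J_0,F_1+F_0\rangle|_B.
\]
As $RR^*+s\geq\delta_0$, the assertion follows.
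\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(c)]
Fix a unit vector $\xi$, put $\gamma\coloneqq|J_0\xi|^2$, and let $0<\delta<\min\{\gamma,\delta_0\}$. Let $\sigma$ be $1$-periodic, equal to $\delta$ on a fraction $(\gamma+\delta)/(2\gamma)$ of the period and to $-\delta$ on the rest. Then $\gamma/(\gamma+\sigma)$ has mean $1$. For $s_n(x)\coloneqq\sigma(n\xi\cdot x)$, the laws $\Lambda_{s_n}\in\cW(K)$ are uniformly bounded self-adjoint coefficients. Let $\Lambda$ be the $H$-limit of a subsequence. We show $\Lambda=\Lambda_0$.

Given $E\in M$ with $\langle J_0,E\rangle=0$ and $q\in\K$, define on $B$
\[
 q_n\coloneqq\frac{\gamma q}{\gamma+s_n},\qquad E_n\coloneqq E-(q_n-q)J_0\xi\otimes\xi,\qquad J_n\coloneqq E_n+q_nJ_0.
\]
Then $\langle J_0,E_n\rangle=\gamma(q-q_n)=s_nq_n$, so $(E_n,J_n)$ takes values in $\Lambda_{s_n}$. The function $q_n-q$ depends only on $\xi\cdot x$ and is periodic with mean zero. Thus $E_n-E$ is the gradient of a weakly null sequence in $H^1(B)^N$. Moreover, $\dive J_n=0$, because $J_n\xi$ is constant. By Lemma \ref{lem:cut} and Theorem \ref{thm:comp}(b), $(E,E+qJ_0)\in\Lambda(x)$ a.e.\ in $B$.

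Using constant sequences on $\Omega\setminus\overline B$, we conclude that $L_2(\Lambda_0)\subseteq L_2(\Lambda)$. Since $Q$ maps both sets bijectively onto $\ran(Q)$, they are equal.
\end{proof}

\section{Two phases of opposite sign}\label{s:G}

In this section $\K=\R$, $N=1$, and $\kappa$ is as in Theorem \ref{thm:C}. We combine the sphere assemblages of Hashin and Shtrikman \cite{HS62} with the classical resonances of a negative shell, cf.\ \cite{NMM94}. The difficulty is to retain uniform well-posedness. This is achieved by bringing only the dipole mode close to resonance.

A radial function $\sigma\colon B_1\to\{1,-\kappa\}$ on the unit ball is a \textbf{cell of conductivity $\lambda$} if
\begin{enumerate}
\item[\textbf{(c1)}] $\sigma$ is well-posed on $B_1$;
\item[\textbf{(c2)}] for each spherical harmonic $Y$ of degree $\ell\geq1$, the solution of $\dive\sigma\nabla u=0$ with boundary value $Y$ has normal flux $\mu_\ell Y$, where $\mu_1=\lambda$ and $\inf_\ell\mu_\ell/\ell>0$.
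\end{enumerate}

\begin{lemma}\label{lem:cell}
For every $\lambda>0$ there is a cell of conductivity $\lambda$.
\end{lemma}
\begin{proof}
For $\lambda=1$ take $\sigma=1$. Otherwise, consider on $\R^d$ the coefficient $\sigma_s$ that equals $-\kappa$ for $s<r<1$ and $1$ elsewhere, where $r=|x|$. For $\ell\geq1$ put $m\coloneqq\ell+d-2$ and $k\coloneqq\ell+m$. The solution that equals $r^\ell Y$ for $r<s$ is, by the transmission conditions, equal to
\[
 \frac{(\kappa m-\ell)r^\ell+\ell(1+\kappa)s^kr^{-m}}{\kappa k}\,Y
\]
in the shell, and to $(C_\ell r^\ell+D_\ell r^{-m})Y$ for $r>1$. Here
\begin{gather*}
 \kappa k^2C_\ell=\ell m(1+\kappa)^2(s^k-\gamma_\ell),\qquad
 \kappa k^2D_\ell=\ell(1+\kappa)(\kappa m-\ell)(1-s^k),\\
 \gamma_\ell\coloneqq\frac{(\kappa\ell-m)(\kappa m-\ell)}{\ell m(1+\kappa)^2}
 =1-\frac{\kappa}{(1+\kappa)^2}\Big(4+\frac{(d-2)^2}{\ell m}\Big).
\end{gather*}
The sequence $(\gamma_\ell)_\ell$ is non-decreasing, and the assumption on $\kappa$ says that $0<\gamma_1<1$. Let $s_0\coloneqq\gamma_1^{1/d}$. On a small interval $I$ around $s_0$ we have, for some $c>0$,
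\[
 \gamma_\ell-s^k\geq\gamma_1-s^{d+2}\geq c\qquad(\ell\geq2).
\]
Consequently, the numbers
\[
 \beta_\ell(s)\coloneqq-\frac{D_\ell}{C_\ell}=\frac{(\kappa m-\ell)(1-s^k)}{m(1+\kappa)(\gamma_\ell-s^k)}
\]
satisfy $|\beta_\ell|\leq1/c$ on $I$ for $\ell\geq2$. In contrast, $\beta_1$ has a simple pole at $s_0$. Hence it takes every real value of sufficiently large modulus on $I\setminus\{s_0\}$.

For small $\rho\in(0,1)$ we may therefore choose $s\in I\setminus\{s_0\}$ such that $t_\ell\coloneqq\beta_\ell(s)\rho^k$ satisfies
\[
 t_1=\frac{\lambda-1}{\lambda+d-1},\qquad|t_\ell|\leq\frac1{2d}\quad(\ell\geq2).
\]
Put $\sigma\coloneqq\sigma_s(\cdot/\rho)$ on $B_1$. For $r>\rho$, the solution of degree $\ell$ that is regular at the origin is a non-zero multiple of $(r^\ell-t_\ell r^{-m})Y$. Since $t_\ell\neq1$, and since the regular solutions of degree $0$ are constant, the homogeneous Dirichlet problem has only the trivial solution. Moreover,
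\[
 \mu_\ell=\frac{\ell+mt_\ell}{1-t_\ell}.
\]
As $m\leq(d-1)\ell$, we get $\mu_1=\lambda$ and $\mu_\ell\geq\ell/4$ for $\ell\geq2$.

It remains to see that the self-adjoint operator representing $\int\sigma\nabla u\cdot\nabla v$ on $H_0^1(B_1)$ is Fredholm. It is reduced by the orthogonal decomposition into the $H_0^1$-spaces of the three regions and the two-dimensional spaces of functions $h(r)Y$ that are harmonic off the two interfaces, with $Y$ running through an orthonormal basis of spherical harmonics. On the first three spaces it is $1$ or $-\kappa$. In each of the remaining spaces take the basis in which $h$ equals $1$ on one interface and $0$ on the other. As $\ell\to\infty$, these two functions, once normalised, become orthogonal for both forms. Each carries asymptotically half its Dirichlet integral on either side of its interface. So the blocks tend to $(1-\kappa)/2\neq0$ times the identity. This proves (c1).
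\end{proof}

\begin{lemma}\label{lem:assemblage}
Let $\lambda_1,\lambda_2>0$. There is $K$ with the following property. Whenever $O_1,O_2$ are disjoint open subsets covering $\Omega$ up to a null set, $\lambda\coloneqq\lambda_1\one_{O_1}+\lambda_2\one_{O_2}$ is an $H$-limit of $\{1,-\kappa\}$-valued coefficients in $\cW(K)$.
\end{lemma}
\begin{proof}
Fix cells of conductivities $\lambda_1$ and $\lambda_2$. All constants below depend on these two cells only. By Vitali's theorem, fill $O_1$ and $O_2$, up to a null set, with disjoint balls $B_j$ of radius at most $1/n$. On each ball in $O_i$, let $a_n$ be the rescaled cell of conductivity $\lambda_i$.

Put $b(u,v)\coloneqq\int_\Omega a_n\nabla u\cdot\nabla v$ and $V_0\coloneqq\bigoplus_jH_0^1(B_j)$. By (c1) and scale invariance, $b$ is uniformly invertible on $V_0$. Hence $H_0^1(\Omega)$ is the direct sum of $V_0$ and its $b$-orthogonal complement $V_1$, with uniformly bounded projections. Let $u\in V_1$, and let $\tilde u_j$ be the harmonic function in $B_j$ with the same trace. Since $\dive a_n\nabla u=0$ in $B_j$, conditions (c2) and (c1) give, in turn,
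\[
 \int_{B_j}a_n|\nabla u|^2\geq c\int_{B_j}|\nabla\tilde u_j|^2\geq c'\int_{B_j}|\nabla u|^2.
\]
Summing over $j$ shows that $b$ is uniformly coercive on $V_1$. Being block diagonal, $b$ is uniformly invertible on $H_0^1(\Omega)$. By Lemma \ref{lem:schur}, $a_n\in\cW(K)$ with $K$ independent of $n$, $O_1$ and $O_2$.

To identify the limit, fix $\xi\in\R^d$. Let $u_n\in V_0$ solve $\dive a_n(\xi+\nabla u_n)=0$ in each $B_j$. Then $(\nabla u_n)_n$ is bounded, and $\|u_n\|=O(1/n)$ by Poincar\'e's inequality. By (c2), the field $J_n\coloneqq a_n(\xi+\nabla u_n)-\lambda\xi$ has vanishing normal trace on each $\partial B_j$. So each $\one_{B_j}J_n$ is divergence-free on $\R^d$ and has mean zero. It follows that $\dive J_n=0$ and $J_n\wto0$. By Lemma \ref{lem:cut} and Theorem \ref{thm:comp}(b), every subsequential $H$-limit $a$ satisfies $a\xi=\lambda\xi$. Hence $(a_n)_n$ $H$-converges to $\lambda$.
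\end{proof}

We need the following part of the description of mixtures of two positive phases.

\begin{theorem}[{\cite{MT85,LC86}; see \cite[Theorems 2.1.2 and 2.2.13]{A02}}]\label{thm:MT}
Let $0<\alpha<\beta$ have harmonic mean $h$ and arithmetic mean $g$. Let $a$ be a measurable symmetric matrix field whose eigenvalues $\nu_1,\dots,\nu_d$ lie in $[h,g]$ and satisfy
\[
 \sum_{i=1}^d\frac1{\nu_i-\alpha}\leq\frac1{h-\alpha}+\frac{d-1}{g-\alpha},\qquad
 \sum_{i=1}^d\frac1{\beta-\nu_i}\leq\frac1{\beta-h}+\frac{d-1}{\beta-g}
\]
almost everywhere. Then $a$ is an $H$-limit of $\{\alpha,\beta\}$-valued scalar coefficients.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $a$ be uniformly positive definite. Theorem \ref{thm:MT} applies with $\alpha=1/\beta$ and $\beta$ large. Indeed, $h\to0$ and $g\to\infty$ as $\beta\to\infty$. In the first inequality only the right-hand side tends to infinity. The two sides of the second are asymptotic to $d/\beta$ and $(2d-1)/\beta$.

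Thus $a$ is an $H$-limit of $\{\alpha,\beta\}$-valued coefficients. For these, convergence almost everywhere implies $H$-convergence. We may therefore assume that their level sets are open up to null sets. By Lemma \ref{lem:assemblage}, all of them lie in the closure of the $\{1,-\kappa\}$-valued elements of one metrisable space $\cW(K)$. Hence so does $a$.

If $a$ is uniformly negative definite, apply this result to $-a/\kappa$ and the phases $1$ and $-1/\kappa$, and multiply by $-\kappa$. The converse follows from Theorem \ref{thm:A} and Remark \ref{rem:same}.
\end{proof}

\begin{remark}
Locality fails if the solution operators are only required to converge on $L_2(\Omega)$. By Rellich's theorem, $H$-convergence implies norm convergence of these operators on $L_2(\Omega)$. By Theorem \ref{thm:C} and a diagonal argument, every strong limit of solution operators of positive conductivities, even of unbounded contrast, is thus also a strong limit of solution operators of well-posed $\{1,-\kappa\}$-valued coefficients. For $d=3$ such limits can be nonlocal, see \cite{BB98,CS02}.
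\end{remark}

\section{Random media}\label{s:rand}

Theorem \ref{thm:B} reduces Theorem \ref{thm:D} to the identification of the limit. Since there is no energy to minimise, we use a least squares functional. For bounded open $A\subseteq\R^d$ put
\[
 \cN(A)\coloneqq\nabla H_0^1(A)^N\times(\nabla H^1(A)^N)^\perp\subseteq L_2(A;M\times M).
\]
Its elements have mean zero. Extension by zero maps $\cN(A)$ into $\cN(A')$ if $A\subseteq A'$, and into $\ker(Q)$ if $A\subseteq\Omega$. For a stationary law and $\zeta\in M\times M$ define
\[
 \Phi(\omega,A,\zeta)\coloneqq\inf_{w\in\cN(A)}\int_A\dist\big(\zeta+w(x),\Lambda(\omega,x)\big)^2\,dx.
\]
This quantity is measurable in $\omega$, stationary, and bounded by $C(1+|\zeta|)^2|A|$. It is subadditive under finite partitions of $A$ into open sets, up to null sets. The subadditive ergodic theorem \cite{AK81}, in the form \cite[Proposition 1]{DM86}, gives a deterministic number $\Phi_{\hom}(\zeta)$ such that, almost surely,
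\begin{equation}\label{eq:erg}
 \lim_{\varepsilon\to0}\varepsilon^d\,\Phi(\omega,A/\varepsilon,\zeta)=|A|\,\Phi_{\hom}(\zeta)\quad\text{for every cube }A.
\end{equation}
The function $(\Phi/|A|)^{1/2}$ is $1$-Lipschitz in $\zeta$. Hence the exceptional set can be chosen independently of $\zeta$, and $\Phi_{\hom}$ is continuous. We set
\[
 \Lambda_{\hom}\coloneqq\{\zeta\in M\times M;\Phi_{\hom}(\zeta)=0\}.
\]

\begin{proof}[Proof of Theorem \ref{thm:D}]
Fix $\omega$ for which \eqref{eq:erg} holds. Let $\Phi_n(A,\zeta)$ be defined like $\Phi$, with $\Lambda_n$ in place of $\Lambda(\omega,\cdot)$. By scaling, $\Phi_n(A,\zeta)\to|A|\Phi_{\hom}(\zeta)$ for all cubes $A\Subset\Omega$. By compactness we may assume that $(\Lambda_n)_n$ $H$-converges to some $\Lambda_\infty$. We have to show $\Lambda_\infty(x)=\Lambda_{\hom}$ a.e.

Let $\zeta\in\Lambda_{\hom}$, and let $A\Subset\Omega$ be a cube. Divide $A$ into $k_n^d$ equal cubes $A_{n,i}$, where $k_n\to\infty$ so slowly that $\sum_i\Phi_n(A_{n,i},\zeta)\to0$. Taking almost minimisers and nearest points, we find on $A$ functions
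\[
 y_n=\zeta+w_n+r_n\quad\text{with}\quad y_n(x)\in\Lambda_n(x),\quad w_n\in\bigoplus_i\cN(A_{n,i}),\quad\|r_n\|\to0.
\]
Since $Qw_n=0$, the elements $\one_Ay_n+\one_{\Omega\setminus A}S_{\Lambda_n}0$ of $L_2(\Lambda_n)$ have bounded images under $Q$. By (w2) and (w3) they are bounded. Thus $(w_n)_n$ is bounded. It has mean zero on each $A_{n,i}$, so $w_n\wto0$. By Lemma \ref{lem:cut} and Theorem \ref{thm:comp}(b), $\zeta\in\Lambda_\infty(x)$ a.e.\ in $A$. Using countably many $\zeta$ and $A$, we get $\Lambda_{\hom}\subseteq\Lambda_\infty(x)$ a.e.

Conversely, let $z\in L_2(\Lambda_\infty)$ and $z_n\coloneqq S_{\Lambda_n}Qz$. Then $w_n\coloneqq z_n-z=(\nabla u_n,J_n)$ is a weakly null sequence in $\ker(Q)$. Pass to a subsequence such that $|w_n|^2\,dx\to\mu$ vaguely, and let $A\Subset\Omega$ be a cube with $\mu(\partial A)=0$. For $\varphi\in C_c^\infty(A;\R)$ we have $\varphi\nabla u_n-\nabla(\varphi u_n)\to0$. For $v\in H^1(A)^N$ with mean zero,
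\[
 \langle\varphi J_n,\nabla v\rangle=-\langle J_n,v\otimes\nabla\varphi\rangle.
\]
By the theorems of Poincar\'e and Rellich, this tends to zero uniformly for $\|\nabla v\|\leq1$. Hence $\dist(\varphi w_n,\cN(A))\to0$. By \eqref{eq:approx}, there are $\tilde w_n\in\cN(A)$ with $\tilde w_n-w_n\to0$ in $L_2(A)$. For every $\zeta$ we infer
\[
 |A|\Phi_{\hom}(\zeta)\leq\limsup_{n\to\infty}\int_A|\zeta+\tilde w_n-z_n|^2=\int_A|\zeta-z|^2.
\]
Take $\zeta=z(x_0)$ at a Lebesgue point $x_0$, and let such cubes, centred at $x_0$, shrink. Then $\Phi_{\hom}(z(x_0))=0$. By Theorem \ref{thm:HU}, $\Lambda_\infty(x)\subseteq\Lambda_{\hom}$ a.e.
\end{proof}

\begin{example}
Consider a stationary ergodic point set with mutual distances at least $4$. Let the coefficient be $-\kappa$ on the unit balls around these points and $1$ elsewhere. Rescale by $\varepsilon_n$, keep only the inclusions whose concentric doubles lie in $\Omega$, and call the result $a_n$.

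Uniform well-posedness is checked as in the periodic case \cite{BR16,BDT19}. There is $C_d$ such that $\int_{B_1}|\nabla u|^2\leq C_d\int_{B_2\setminus B_1}|\nabla u|^2$ for all $u\in H^1(B_2)$ that are harmonic in $B_1$. On functions supported in the inclusions, $\int a_n|\nabla u|^2=-\kappa\|\nabla u\|^2$. On their orthogonal complement, $\int a_n|\nabla u|^2\geq\frac{1-\kappa C_d}{1+C_d}\|\nabla u\|^2$. The two spaces are also orthogonal for the form of $a_n$. So Theorem \ref{thm:D} applies for $0<\kappa<1/C_d$, and the limit is a deterministic matrix.

By the contraction principle, Theorem \ref{thm:D} still applies after adding a stationary nonlinearity that vanishes at zero and has a sufficiently small Lipschitz constant. The resulting laws are not monotone and need not have a potential.
\end{example}

\section{Conclusion}\label{s:con}

Uniform well-posedness suffices for the compactness and locality statements of homogenisation theory. For linear equations it is also necessary, so Theorem \ref{thm:A} characterises the bounded, relatively $H$-compact families of coefficients. For systems with at least $d$ real components, the class of coefficients has to be completed by pointwise relations.

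Two questions are not settled here. For $d\geq3$, the cells of Section \ref{s:G} do not cover the contrasts $\frac1{d-1}\leq\kappa\leq d-1$; in this range we only know that the limits are symmetric and definite. Furthermore, Theorem \ref{thm:D} is qualitative, and rates of convergence under mixing assumptions remain to be found.

\end{document}
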